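\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\p}{\partial}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\od}{\mathrm{od}}
\newcommand{\sd}{\mathsf d}
\newcommand{\ssb}{\mathsf b}
\newcommand{\sk}{\mathsf k}
\newcommand{\II}{\mathrm{II}}
\newcommand{\IIo}{\mathring{\mathrm{II}}}
\newcommand{\Le}{\log\tfrac1\eps}
\newcommand{\one}{\mathbf 1}
\newcommand{\CR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\begin{document}
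\title[Entanglement entropy in curved spacetime]{The entanglement entropy of the Dirac field in curved spacetime and its logarithmic term for black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the entanglement entropy of the free Dirac field across a closed surface in a four-dimensional globally hyperbolic spacetime with compact Cauchy surfaces. The field is in an arbitrary pure quasi-free Hadamard state, regularized on a length scale~$\eps$. We prove an area law and determine the next term. It is logarithmic, it is independent of the state, the cutoff function and the Cauchy surface, and it is given by the conformal anomaly. For a massless field and a section of the Kerr horizon of area~$A$, it equals $\frac7{180}\log(A/\eps^2)$. The main tool is a second-order trace formula for Hankel-type operators which remains valid for the non-smooth von Neumann function.
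\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Entanglement entropy measures the correlations between two parts of a quantum system in a pure state. Its study in field theory began with the proposal that it accounts for the entropy of black holes~\cite{BKLS,Sr}. Path integral computations on conical manifolds have since led to a detailed picture. In four spacetime dimensions, the entropy across a surface should grow like the area divided by the square of the cutoff length. The next term should be logarithmic, with a coefficient that depends only on the geometry~\cite{SU,So08}. For a horizon, this coefficient enters the correction to the Bekenstein--Hawking formula against which microscopic theories of gravity are tested~\cite{So95,Sen}.

On the rigorous side, Finster, Lottner and Sobolev~\cite{FLS} proved the area law for the regularized Dirac vacuum in Minkowski spacetime. For the Schwarzschild horizon, Finster and Lottner~\cite{FL} computed the entropy of a fixed angular mode. In this paper we prove the predicted two-term formula in curved spacetime. No symmetry of the spacetime, the surface or the state is assumed.

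Let us describe the setting and the results. Let $(\mathscr M,g)$ be a four-dimensional globally hyperbolic spin spacetime with a closed, smooth, spacelike Cauchy surface~$N$. Let $\Lambda\subset N$ be a region with smooth boundary~$\Sigma$. As recalled in Section~\ref{sec:phys}, the Dirac Hamiltonian of mass~$m$ has the form $\tau_3D+m\tau_1$. Here $D$ is the Dirac operator of~$N$, and $\tau_1,\tau_2,\tau_3$ are Pauli matrices acting on the chirality index. A pure quasi-free state is described by an orthogonal projection~$\Pi$, and we put $\Gamma=1-2\Pi$.

A \emph{cutoff function} is an even Schwartz function $\phi$ with $0<\phi\le1$ which equals~$1$ near the origin and satisfies $\phi(t)\le Ce^{-c|t|}$ for some $c>0$. For small $\eps>0$ we define the \emph{regularized projection} by
\begin{equation}\label{eq:reg}
\Pi^{(\eps)}=\tfrac12\big(1-\Gamma^{(\eps)}\big),\qquad \Gamma^{(\eps)}=\sgn\big(\Phi\Gamma\Phi+(1-\Phi^2)\tau_2\big),\qquad \Phi=\phi(\eps D).
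\end{equation}
With the entropy functions
\[
\eta_\vk(t)=\frac{\log(t^\vk+(1-t)^\vk)}{1-\vk},\qquad \eta_1(t)=-t\log t-(1-t)\log(1-t),
\]
the R\'enyi entanglement entropy is
\[
S_\vk(\Pi^{(\eps)},\Lambda)=\tr\eta_\vk\big(\chi_\Lambda\Pi^{(\eps)}\chi_\Lambda\big).
\]
The case $\vk=1$ is the von Neumann entropy.

We write $|\Sigma|$ for the area of $\Sigma$ and $\mathsf e(\Sigma)$ for its Euler characteristic. Let $\II$ be its second fundamental form in $\mathscr M$, let $\IIo$ be the trace-free part, and put $|\IIo|^2=\sum_{a,b}g(\IIo_{ab},\IIo_{ab})$. This quantity may be negative. Finally, $W$ is the sectional curvature of the tangent plane of $\Sigma$ formed with the Weyl tensor, see~\eqref{eq:weyl}.

\begin{thm}\label{thm:main}
Let $\Pi$ be a pure quasi-free Hadamard state, let $\phi$ be a cutoff function, and let $\vk\ge1$. Then, as $\eps\searrow0$,
\begin{equation}\label{eq:main}
S_\vk(\Pi^{(\eps)},\Lambda)=\mathfrak M_\vk\,\frac{|\Sigma|}{\eps^2}+\mathfrak L_\vk\Le+o\big(\Le\big).
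\end{equation}
The constant $\mathfrak M_\vk>0$ depends only on $\vk$ and $\phi$, and
\begin{equation}\label{eq:L}
\mathfrak L_\vk=-2a_\vk\,\mathsf e(\Sigma)+\frac{c_\vk}{2\pi}\int_\Sigma\big(2W-|\IIo|^2\big)-\frac{1+\vk}{24\pi\vk}\,m^2|\Sigma|,
\end{equation}
where
\[
a_\vk=\frac{(1+\vk)(37\vk^2+7)}{2880\,\vk^3},\qquad c_\vk=\frac{(1+\vk)(17\vk^2+7)}{960\,\vk^3}.
\]
\end{thm}

The numbers $a_1=\frac{11}{360}$ and $c_1=\frac1{20}$ are the conformal anomaly coefficients of the Dirac field. The theorem applies to an asymptotically flat black hole once the latter is put in a box. To do so, one cuts a spacelike slice through $\Sigma$ at any finite distance and closes it up smoothly. The two coefficients do not depend on how this is done.

\begin{cor}\label{cor:bh}
Let $\Sigma$ be a section of a Killing horizon, and let $e_1,e_2$ be a local orthonormal frame of~$\Sigma$. Then
\[
\mathfrak L_1=\frac7{180}\,\mathsf e(\Sigma)-\frac1{40\pi}\int_\Sigma\Big(\mathrm{Ric}(e_1,e_1)+\mathrm{Ric}(e_2,e_2)-\tfrac13\mathrm{Scal}\Big)-\frac{m^2|\Sigma|}{12\pi}.
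\]
For the Kerr--Newman black hole with charge $Q$, rotation parameter $\mathsf a$ and horizon radius $r_+$,
\[
\mathfrak L_1=\frac7{90}-\frac{Q^2}{10r_+^2}\Big(1+\frac{r_+^2+\mathsf a^2}{\mathsf a\,r_+}\arctan\frac{\mathsf a}{r_+}\Big)-\frac{m^2(r_+^2+\mathsf a^2)}3.
\]
\end{cor}

The next theorem shows that no divergent part of the entropy depends on the state, including whatever is hidden in the remainder of~\eqref{eq:main}.

\begin{thm}\label{thm:diff}
For two pure quasi-free Hadamard states $\Pi$, $\widetilde\Pi$ and $\vk\ge1$,
\[
\lim_{\eps\searrow0}\Big(S_\vk(\Pi^{(\eps)},\Lambda)-S_\vk(\widetilde\Pi^{(\eps)},\Lambda)\Big)=\tr\Big(\eta_\vk(\chi_\Lambda\Pi\chi_\Lambda)-\eta_\vk(\chi_\Lambda\widetilde\Pi\chi_\Lambda)\Big).
\]
The operator on the right is trace class. Its trace is independent of $\phi$ and of the Cauchy surface through~$\Sigma$.
\end{thm}

A few words are due on the \emph{choice of the regularization}. In~\cite{FLS} the projection $\Pi$ is multiplied by a cutoff. This produces a mixed state, whose bulk entropy has to be subtracted. The state~\eqref{eq:reg} is pure. At momenta well below $1/\eps$ it agrees with $\Pi$. At high momenta it goes over into the product state $\frac12(1-\tau_2)$, in the same way as with a Wilson mass term. Hence $S_\vk$ is the entanglement entropy of a pure state, with no subtraction. We do not treat the mixed regularization or the range $\vk<1$, and we do not prove that the remainder in~\eqref{eq:main} is bounded.

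We next discuss \emph{earlier work}. Formula~\eqref{eq:L} is a prediction of the physics literature. For $\vk=1$ and $m=0$ it is due to Solodukhin~\cite{So08}. The R\'enyi coefficients were studied by Fursaev~\cite{Fu} and by Lee, McGough and Safdi~\cite{LMS}. The latter authors conjectured that $W$ and $|\IIo|^2$ enter with a single coefficient for all $\vk$; see~\cite{BCPRS} for a derivation in defect field theory. For the mass term see~\cite{HW}, for black holes~\cite{So95,MS,Sen}, and for the dependence on the state~\cite{MW}. A recent computation for spheres in flat spacetime is~\cite{AM}. These works use the replica trick, formal mode sums or numerics. The mathematical results beyond~\cite{FLS,FL} that we know of concern the enhanced area law~\cite{BM}, a logarithmic term for cubes and polynomial test functions of low degree~\cite{Bo}, and bounds on other entanglement measures in curved spacetime~\cite{HS}. To our knowledge, the logarithmic term for a black hole has not been proved before.

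Mathematically, the entropy is the trace of a function $f$ of the part of $\Gamma^{(\eps)}$ which connects the two sides of~$\Sigma$. Complete expansions of related traces were obtained by Widom~\cite{Wi} for smooth symbols and smooth test functions. There are two obstacles here. First, the logarithm lies two orders below the leading term, and it collects contributions from all scales between $\eps$ and~$1$. Second, for $\vk=1$ the function $f(z)$ behaves like $-z^2\log|z|$. So it just fails to have the two derivatives that a second-order expansion needs.

Like~\cite{LSS,FLS}, we begin with polynomials. For these the logarithmic coefficient is the residue of a multiple integral. Current conservation makes it independent of the Cauchy surface, and it is then fixed by symmetric examples. In order to pass to general~$f$, we compare $N$ with the cylinder $\R\times\Sigma$. A related expansion is used formally in~\cite{RS}. The difference of the two operators has squared Hilbert--Schmidt norm $O(\log\frac1\eps)$, so that a second-order estimate of Koplienko type~\cite{Ko} has exactly the right size. The singularity of $f$ is controlled with the boost generator, through the one-particle form of the Bisognano--Wichmann theorem~\cite{BW}.

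The plan of the paper is the following. Section~\ref{sec:phys} contains the physical preliminaries. The main mathematical result, Theorem~\ref{thm:trace}, is stated in Section~\ref{sec:trace}. Section~\ref{sec:bounds} provides bounds on kernels and Schatten--von Neumann norms, and Section~\ref{sec:1d} treats a one-dimensional model. Theorem~\ref{thm:trace} is proved in Section~\ref{sec:poly} (the coefficient for polynomials) and Section~\ref{sec:general} (general test functions). The results stated above are deduced in Section~\ref{sec:proof}.

\medskip\noindent{\bf Units and notational conventions.}
We set $\hbar=c=1$ and use the signature $(-+++)$. Sectional curvatures are positive in de Sitter space. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm, and $\langle x\rangle=(1+|x|^2)^{1/2}$. With $J=2\chi_\Lambda-1$, the \emph{off-diagonal part} of an operator $A$ is $A^\od=\frac12(A-JAJ)$. On a line or a cylinder with coordinate $r$ we take $J=\sgn r$. The constants implied by $\lesssim$ may depend on the geometry, the state and $\phi$, but not on~$\eps$.

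\section{Physical preliminaries}\label{sec:phys}
\subsection{The Dirac equation in a globally hyperbolic spacetime}
In Gaussian coordinates near $N$ we have $g=-dt^2+g_t$. We identify the spinors at different times by parallel transport and absorb the square root of the volume density. Then the Dirac equation reads (see~\cite{BGM,GS})
\[
i\p_t\psi=H(t)\psi,\qquad H(t)=\tau_3D(t)+m\tau_1 .
\]
It acts on $L^2(N;\C^2\otimes S)$, where $S$ is the spinor bundle of $N$. The operator $D(t)$ is the Dirac operator of $g_t$, and $D=D(0)$.

Let $r$ be the signed distance from $\Sigma$, positive in $\Lambda$. The same identification along the $r$-geodesics gives, in a collar of $\Sigma$,
\[
D=\sigma_3p+D_{\Sigma,r},\qquad p=-i\p_r .
\]
Here $\sigma_3$ is the Hermitian Clifford multiplication by $\p_r$. The tangential operators $D_{\Sigma,r}$ anticommute with $\sigma_3$, and $D_\Sigma=D_{\Sigma,0}$ is the Dirac operator of~$\Sigma$.

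Let $K_\parallel$ and $K_\perp$ be the sectional curvatures of $\mathscr M$ for the tangent and the normal plane of~$\Sigma$. Let $K_{\rm mix}$ be the sum of those for the four mixed planes of an adapted orthonormal frame. Then
\begin{equation}\label{eq:weyl}
W=\tfrac13(K_\parallel+K_\perp)-\tfrac16K_{\rm mix}.
\end{equation}

\subsection{Hadamard states and their entanglement entropy}
All states are quasi-free and invariant under the global phase symmetry. We need the following known facts~\cite{SV00,SV,Ho,GS}.

\begin{prop}\label{prop:had}
Pure Hadamard states exist, and the projections of any two of them differ by a smoothing operator. Ground states of static spacetimes are Hadamard. For a pure Hadamard state, the following holds.
\begin{enumerate}
\item The time evolution $\Gamma(t)$ of $\Gamma$ is a smooth family of classical pseudo-differential operators of order zero. Its principal symbol is the sign of the principal symbol of $H(t)$.
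\item Off the diagonal, the kernel of $\Gamma$ on any Cauchy surface is obtained by restricting a bi-solution of the Dirac equation which is smooth at spacelike separation. Near the diagonal, this bi-solution is a first-order operator applied to $U_1/s+U_2\log s+U_3$. Here $s$ is the squared geodesic distance, and the $U_j$ have any prescribed smoothness.
\end{enumerate}
\end{prop}

In a chart we write $D(t)=-ia^j\p_j+a^0$. We assign weight one to $m$, to $a^0$ and to each derivative. An expression is \emph{local of weight $k$} if it is a universal polynomial of weight $k$ in these quantities, with coefficients depending on the $a^j$ and on the covector~$\xi$. The term of degree $-k$ in the symbol of $\Gamma$ is local of weight $k$. Indeed, the relation $\Gamma^2=1$ determines recursively the part of this term which commutes with the principal symbol. The relation $i\p_t\Gamma=[H,\Gamma]$ determines the part which anticommutes with it.

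The entropy of a quasi-free state is the trace of $\eta_\vk$ of its one-particle density operator, see~\cite[Section~2.2]{FLS}. Put $T=\chi_\Lambda\Pi^{(\eps)}\chi_\Lambda$ and $C=(1-\chi_\Lambda)\Gamma^{(\eps)}\chi_\Lambda$. Then $C^*C=4T(1-T)$, and the operator
\[
B_\eps:=(\Gamma^{(\eps)})^\od=C+C^*
\]
satisfies $B_\eps^2=C^*C\oplus CC^*$. Since $\eta_\vk(t)=\eta_\vk(1-t)$, we obtain
\begin{equation}\label{eq:SB}
S_\vk(\Pi^{(\eps)},\Lambda)=\tr f_\vk(B_\eps),\qquad f_\vk(z)=\tfrac12\,\eta_\vk\Big(\tfrac12\big(1-\sqrt{1-z^2}\big)\Big).
\end{equation}

\section{The trace formula}\label{sec:trace}
\begin{cond}\label{cond:f}
The function $f\in C^1(\R)\cap C^2(\R\setminus\{0\})$ is real and even, $f(0)=0$, and $|f''(z)|\lesssim\log(1/|z|)$ near the origin.
\end{cond}

We apply $f$ only to operators whose norms are bounded by a fixed constant. Norms of $f$ refer to the corresponding interval.

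In order to define the coefficients, we introduce on $L^2(\R;\C^2\otimes\C^2)$ the operators
\[
\sd=\sigma_3p+\sigma_1,\qquad b_\lambda=F(\lambda\sd)^\od\quad(\lambda>0),\qquad
F(t)=\frac{\phi(t)^2\sgn(t)\,\tau_3+(1-\phi(t)^2)\,\tau_2}{\sqrt{\phi(t)^4+(1-\phi(t)^2)^2}},
\]
where the $\sigma_j$ are Pauli matrices acting on the second factor. We put
\begin{gather*}
\mathfrak M(f)=\frac1{2\pi}\int_0^\infty\lambda\,\tr f(b_\lambda)\,d\lambda,\qquad I_k(f)=\frac2\pi\int_\R s^kf(\sech\pi s)\,ds,\\
a(f)=\tfrac18I_0(f)+\tfrac12I_2(f),\qquad c(f)=\tfrac18I_0(f)+\tfrac32I_2(f),\\
\mathfrak L(f)=-2a(f)\,\mathsf e(\Sigma)+\frac{c(f)}{2\pi}\int_\Sigma\big(2W-|\IIo|^2\big)-\frac{I_0(f)}{2\pi}\,m^2|\Sigma| .
\end{gather*}

\begin{thm}\label{thm:trace}
If $f$ satisfies Condition~\ref{cond:f}, then
\[
\Delta_\eps(f):=\tr f(B_\eps)-\mathfrak M(f)\,|\Sigma|\,\eps^{-2}=\mathfrak L(f)\Le+o\big(\Le\big).
\]
\end{thm}

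\section{Bounds on kernels and Schatten--von Neumann norms}\label{sec:bounds}
\subsection{Decomposition into scales}
We use the standard semiclassical calculus~\cite{Zw}. Let $\mathcal A$ be the class of $h$-pseudo-differential operators on $N$ whose symbols have an expansion $\sum h^kq_k(\bx,\xi)$, with Schwartz functions $q_k$ vanishing in a fixed neighborhood of $\xi=0$.

\begin{lem}\label{lem:Q}
For small $h$, the operator under the sign in~\eqref{eq:reg} with $\eps=h$ is invertible, and $\Gamma^{(h)}-\tau_2$ is smoothing. The family $Q_h=-h\p_h\Gamma^{(h)}$ belongs to $\mathcal A$, and its coefficient $q_k$ is local of weight~$k$. Moreover, $\Gamma^{(h)}\to\Gamma$ strongly as $h\searrow0$.
\end{lem}

\begin{proof}
Away from $\xi=0$, the operator $\Gamma$ is semiclassical, and its term of degree $-k$ carries the factor~$h^k$. So if $A$ is a semiclassical operator whose symbol vanishes near $\xi=0$, then $\Gamma A$ and $A\Gamma$ are of the same kind. In particular, $\mathcal A$ is stable under multiplication by $\Gamma$.

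Put $\Psi=1-\Phi^2$ and $X=\Phi\Gamma\Phi+\Psi\tau_2$. Using $\Gamma^2=1$ we get
\[
Y:=X^2-1=-\Phi\Gamma\Psi\Gamma\Phi-\Phi^2\Psi+\Phi\Gamma\Phi\Psi\tau_2+\tau_2\Psi\Phi\Gamma\Phi\in\mathcal A .
\]
The principal symbol of $\Gamma$ anticommutes with $\tau_2$. Hence that of $Y$ is $-2\phi^2(1-\phi^2)$, and $\|Y\|\le\frac12+O(h)$. Thus $\Gamma^{(h)}=X(1+Y)^{-1/2}$.

Since $h\p_h\Phi\in\mathcal A$, also $h\p_hX$ and $h\p_hY$ lie in $\mathcal A$. The Cauchy integral for $(1+Y)^{-1/2}$ now shows that $Q_h\in\mathcal A$. All the operations used preserve locality and weight. For fixed $h$, the operators $X-\tau_2$ and $Y$ are smoothing. The strong convergence follows from $X\to\Gamma$ and the uniform bound on $\|Y\|$.
\end{proof}

We choose the unit of length so small that the lemma holds for $h\le1$. Then
\begin{equation}\label{eq:scales}
\Gamma^{(\eps)}=\Gamma^{(1)}+\int_\eps^1Q_h\,\frac{dh}h .
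\end{equation}

We say that a family $A_h=A_h^\od$ has \emph{order $j$} if, for $\bx$ and $\by$ on opposite sides of $\Sigma$,
\[
|\nabla^lA_h(\bx,\by)|\lesssim h^{j-3-l}\,\langle d(\bx,\by)/h\rangle^{-n}\qquad\text{for all }l,n .
\]
For example, $Q_h^\od$ has order zero. A factor $r$ in the kernel raises the order by one, because $|r|\le d(\bx,\by)$.

\begin{lem}\label{lem:S1}
If $A_h$ has order $j$, then $\|A_h\|\lesssim h^j$ and $\|A_h\|_1\lesssim h^{j-2}$.
\end{lem}

\begin{proof}
The first bound is the Schur test. For the second, cut both sides into cubes of size $h$. After rescaling, the block between two cubes at distance $d$ has a smooth kernel with derivatives $O(h^j\langle d/h\rangle^{-n})$. So its trace norm obeys the same bound. There are $O(h^{-2})$ cubes in each layer parallel to $\Sigma$, and summation gives the claim.
\end{proof}

In particular, $\|B_\eps\|_1\lesssim\eps^{-2}$. In one dimension, the same proof applies to the dyadic pieces of a Fourier multiplier. It gives
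\begin{equation}\label{eq:1dS1}
|u^{(l)}(p)|\lesssim\langle p\rangle^{-\nu-l}\ \text{ for all }l\text{ and some }\nu>0\quad\Longrightarrow\quad\|u(p)^\od\|_1\lesssim1 .
\end{equation}

\subsection{Comparison with the cylinder}
The operator $D_\Sigma$ has index zero. By adding $\sigma_1$ on its kernel we obtain an invertible operator $\widetilde D_\Sigma$ which anticommutes with~$\sigma_3$. Let $\mu_k$ be its positive eigenvalues. On the cylinder $\R\times\Sigma$ we put
\[
M=|\widetilde D_\Sigma|,\qquad D_0=\sigma_3p+\widetilde D_\Sigma,\qquad B^0_\eps=F(\eps D_0)^\od .
\]
Separating variables and rescaling $r$ by $\mu_k$ in each mode, we find
\begin{equation}\label{eq:fibre}
D_0\cong\bigoplus_k\mu_k\sd,\qquad B^0_\eps\cong\bigoplus_kb_{\eps\mu_k},\qquad \sk:=rD_0-\tfrac i2\sigma_3\cong\bigoplus_k\big(r\sd-\tfrac i2\sigma_3\big).
\end{equation}

Let $Q^0_h=-h\p_hF(h(\sigma_3p+D_\Sigma))$. Let $\zeta(r)$ be an even bump function which is supported in the collar and equals $1$ near $r=0$. For $\eps<\eps_1\le1$ we define
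\[
V_h=\zeta\,(Q_h-Q_h^0)^\od\,\zeta,\qquad V=\int_\eps^{\eps_1}V_h\,\frac{dh}h .
\]
We identify the collars in $N$ and in the cylinder, and we extend all operators by zero.

\begin{lem}\label{lem:V}
The family $V_h$ has order one. Uniformly in $\eps_1$,
\begin{gather}
\|B_\eps-B^0_\eps-V\|_1\lesssim\eps_1^{-1},\qquad \|VM^{1/2}\|\lesssim1,\label{eq:V1}\\
|\tr(f'(B^0_\eps)V)|\lesssim\|f'\|_\infty\Le .\label{eq:V2}
\end{gather}
\end{lem}

\begin{proof}
The principal symbols of $Q_h$ and $Q_h^0$ agree at $r=0$, so $V_h$ has order one. Inserting $\zeta$ changes $Q_h^\od$ and $(Q_h^0)^\od$ by $O(h^\infty)$ in trace norm. Replacing $D_\Sigma$ by $\widetilde D_\Sigma$ changes $Q^0_h$ in finitely many modes, by $h$ times a Schwartz function of $hp$. This costs $O(h)$ in trace norm. Together with~\eqref{eq:scales} and Lemma~\ref{lem:S1}, this proves the first bound in~\eqref{eq:V1}.

The Schur test gives $\|V_h\|\lesssim h$ and $\|V_hM\|\lesssim1$. Hence $\|V_hM^{1/2}\|\lesssim h^{1/2}$, and the second bound follows.

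To prove~\eqref{eq:V2}, expand the symbol of $Q_h-Q_h^0$ as
\[
r\,\p_rq_0|_{r=0}+h\,(q_1-q_1^0)|_{r=0}+O(r^2+h^2).
\]
By locality, the explicit part is a linear function $L(\p_ra,\p_ta,m)$ of the mass and of the derivatives of the coefficients $a^j$ on $\Sigma$. We remove it with two symmetries.

The map $A\mapsto-\tau_1A\tau_1$ fixes $\tau_2$ and $Q^0_h$. Moreover, $-\tau_1\Gamma(-t)\tau_1$ solves the evolution equation for the Hamiltonian $\tau_3D(-t)-m\tau_1$. So this map sends $L(\p_ra,\p_ta,m)$ to $L(\p_ra,-\p_ta,-m)$. On off-diagonal operators it is the conjugation by $\tau_1J$.

Next let $\mathcal I$ be the reflection $r\mapsto-r$. Conjugation by $\tau_2\sigma_3\mathcal I$ sends $F(h(\sigma_3p+D_{\Sigma,r}))$ to $F(h(\sigma_3p+D_{\Sigma,-r}))$. So it sends $L(\p_ra,0,0)$ to its negative.

Averaging $V_h$ over the first and then over the second conjugation therefore gives a family $\overline V_h$ of order two. Thus $\|\overline V_h\|_1\lesssim1$. Both unitary operators commute with $B^0_\eps$, so the averaging does not change the trace in~\eqref{eq:V2}.
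\end{proof}

\subsection{Derivatives of traces}
Let $A(t)$ be a self-adjoint $C^2$ family in the trace class, and let $f\in C^2$ with $f(0)=0$. Then
\begin{equation}\label{eq:der}
\frac d{dt}\tr f(A)=\tr(f'(A)\dot A),\qquad
\frac{d^2}{dt^2}\tr f(A)=\tr(f'(A)\ddot A)+\sum_{i,j}\frac{f'(z_i)-f'(z_j)}{z_i-z_j}\,|\dot A_{ij}|^2 .
\end{equation}
Here the $z_i$ are the eigenvalues of $A(t)$, and the matrix elements refer to an eigenbasis. For polynomials this is a direct computation, and the general case follows by approximation in $C^2$. The first formula needs only $f\in C^1$. It implies that $|\tr f(A)-\tr f(A')|\le\|f'\|_\infty\|A-A'\|_1$.

\section{The one-dimensional model}\label{sec:1d}
\subsection{The rapidity representation}
On $L^2(\R;\C^2)$ put $\gamma=\sgn\sd$ and $\ssb=\gamma^\od$. The functions
\[
u^\pm_\theta(r)=(4\pi)^{-1/2}\,\big(e^{\theta/2},\pm e^{-\theta/2}\big)^T\,e^{\pm ir\sinh\theta},\qquad\theta\in\R,
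\]
form a normalized system of generalized eigenfunctions of $\sd$, with eigenvalues $\pm\cosh\theta$. In this representation the boost generator $\sk=r\sd-\frac i2\sigma_3$ equals $-s$, where $s=-i\p_\theta$. The Fourier transform of $\sgn r$ gives
\[
\langle u^\pm_\theta,Ju^\pm_{\theta'}\rangle=\frac{\mp i}{2\pi\sinh\frac{\theta-\theta'}2},\qquad
\langle u^+_\theta,Ju^-_{\theta'}\rangle=\frac{-i}{2\pi\cosh\frac{\theta-\theta'}2},
\]
the first as a principal value. Therefore
\begin{equation}\label{eq:BW}
J=\begin{pmatrix}-\tanh\pi s&-i\sech\pi s\\ i\sech\pi s&\tanh\pi s\end{pmatrix},\qquad
\ssb=\gamma+\tanh(\pi s)J,\qquad \ssb^2=\sech^2\pi s .
\end{equation}

\begin{lem}\label{lem:var}
Let $f$ be an even polynomial with $f(0)=0$, and let $U$ be a real polynomial of degree at most two. Let $\dot\gamma$ be the first variation of $\gamma$ under the perturbation $U(r)\sigma_1$ of $\sd$, that is,
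\[
\dot\gamma=-\frac1\pi\int_\R(\sd-i\omega)^{-1}\,U\sigma_1\,(\sd-i\omega)^{-1}\,d\omega .
\]
Then $\tr(f'(\ssb)\dot\gamma^\od)=-I_0(f)\,U(0)-\frac13c(f)\,U''(0)$.
\end{lem}

\begin{proof}
First let $\hat U\in C_0^\infty(\R)$. Then $\langle p\rangle\dot\gamma$ is bounded. The $j$-th dyadic piece of $\ssb$ contributes $O(2^{-j/2})$ to $\|\ssb\langle p\rangle^{-1}\|_1$. So $f'(\ssb)\dot\gamma$ is trace class. Since $f'(\ssb)$ anticommutes with $J$, we may drop the superscript ``od''.

Write $\theta=\alpha+\beta$ and $\theta'=\alpha-\beta$. The operator $\dot\gamma$ connects only energies of opposite sign, and
\[
\langle u^+_\theta,\dot\gamma u^-_{\theta'}\rangle=\frac{2\langle u^+_\theta,U\sigma_1u^-_{\theta'}\rangle}{\cosh\theta+\cosh\theta'}=-\frac{\tanh\beta}{2\pi\cosh\alpha}\,\hat U(2\sinh\alpha\cosh\beta).
\]
Put $w(s)=f'(\sech\pi s)\tanh\pi s$. By~\eqref{eq:BW},
\[
\langle u^-_{\theta'},f'(\ssb)u^+_\theta\rangle=\check w(\beta):=\frac1{2\pi}\int w(s)\sin(2\beta s)\,ds .
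\]
The trace is twice the real part of the integral of the product of these two kernels. Carrying out the $\alpha$-integration gives
\[
\tr(f'(\ssb)\dot\gamma^\od)=-2\int d\beta\,\check w(\beta)\tanh\beta\int dr\,U(r)\,e^{-2|r|\cosh\beta}.
\]
The kernel of $(\sd-i\omega)^{-1}$ is $O(e^{-\langle\omega\rangle|r-r'|})$. So by dominated convergence the identity extends to polynomials~$U$. For these, the inner integral is $U(0)\sech\beta+\frac14U''(0)\sech^3\beta$. Now we use
\[
\int\frac{\sinh\beta}{\cosh^2\beta}\sin(2\beta s)\,d\beta=\frac{2\pi s}{\cosh\pi s},\qquad
\int\frac{\sinh\beta}{\cosh^4\beta}\sin(2\beta s)\,d\beta=\frac{\pi s(1+4s^2)}{3\cosh\pi s}
\]
and $\pi w(s)\sech\pi s=-\p_sf(\sech\pi s)$. After an integration by parts, the trace equals
\[
-\frac1\pi\int f(\sech\pi s)\Big(2U(0)+\big(s^2+\tfrac1{12}\big)U''(0)\Big)\,ds .
\]
This is the claim.
\end{proof}

\subsection{Small eigenvalues}
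For a self-adjoint operator $A$ and $0<\rho\le1$ we put $R_\rho(A)=\rho(A-i\rho)^{-1}$. This is a contraction, and
\begin{align}
\|\one_{[-\rho',\rho']}(A)v\|&\le\sqrt2\,\|R_\rho(A)v\|\qquad\text{for }\rho'\le\rho,\label{eq:R1}\\
\|R_\rho(A)v\|&\le\|R_\rho(A')v\|+\rho^{-1}\|(A-A')R_\rho(A')v\| .\label{eq:R2}
\end{align}
We use the norm $\|v\|_*=\|\sk v\|+\||\sd|^{1/4}v\|$.

\begin{lem}\label{lem:small}
For all $\lambda>0$ and $0<\rho\le1$,
\begin{equation}\label{eq:small}
\|R_\rho(b_\lambda)v\|\lesssim\frac{\|v\|+\|\sk v\|}{\log(e/\rho)}+\frac{\lambda^{1/4}}\rho\,\big\||\sd|^{1/4}v\big\| .
\end{equation}
Moreover, $\sup_{\|v\|_*\le1}\|R_\rho(b_\lambda)v\|\to0$ as $\rho\searrow0$, uniformly for $\lambda$ in compact subsets of $(0,\infty)$.
\end{lem}

\begin{proof}
Put $b_0=\tau_3\ssb$. By~\eqref{eq:BW}, $R_\rho(b_0)$ is a Fourier multiplier in $s$ of norm at most
\[
\min(1,\rho\cosh\pi s)\lesssim\langle s\rangle/\log(e/\rho).
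\]
In the strip $|\mathrm{Im}\,s|\le\frac14$ we have $\mathrm{Re}\,\sech^2\pi s\ge0$ and $|b_0|\lesssim|\sech\pi s|$. So the multipliers $J$ and $R_\rho(b_0)=\rho(b_0+i\rho)/(\sech^2\pi s+\rho^2)$ are holomorphic and bounded there, uniformly in~$\rho$. Hence they are uniformly bounded on the domain of $|\sd|^{1/4}=(\cosh\theta)^{1/4}$.

The function $F(\lambda t)-\tau_3\sgn t$ is bounded and vanishes for $|t|\le c/\lambda$. Thus $\|(b_\lambda-b_0)v\|\lesssim\lambda^{1/4}\||\sd|^{1/4}v\|$. Now~\eqref{eq:small} follows from~\eqref{eq:R2}.

Next we show that $b_\lambda$ is injective. The multiplier $E=F(\lambda\sd)-\tau_2$ is invertible at every~$p$ and decays exponentially. If $b_\lambda v=0$, then $E\one_{\R_\pm}v$ is real analytic and vanishes on a half-line. So it vanishes identically, and $v=0$.

Consequently $R_\rho(b_\lambda)\to0$ strongly. The unit ball of $\|\cdot\|_*$ is relatively compact in $L^2$, as one sees in the variable~$\theta$. So the supremum tends to zero for each $\lambda$. It is continuous in $\lambda$ and monotone in $\rho$, and Dini's theorem gives the uniformity.
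\end{proof}

Suppose that $v$ vanishes on one half-line and lies in $H^1$ on the other. Then $v$ is a cut-off of its even extension. Since $J$ is bounded on the domain of $|\sd|^{1/4}$, interpolation gives
\begin{equation}\label{eq:interp}
\big\||\sd|^{1/4}v\big\|\lesssim\|v\|^{3/4}\,\|v\|_{H^1(\R_\pm)}^{1/4}.
\end{equation}
By~\eqref{eq:fibre}, the same holds on the cylinder with $D_0$ in place of $\sd$.

\subsection{Summation over the modes}
Let $\mathsf s(\lambda)=\tr f(b_\lambda)$. The operator $F(\lambda(\sigma_3p+\mu\sigma_1))^\od$ is unitarily equivalent to $b_{\lambda\mu}$. We denote its first two $\mu$-derivatives at $\mu=1$ by $\dot b_\lambda$ and $\ddot b_\lambda$. Then $\lambda\mathsf s'$ and $\lambda^2\mathsf s''$ are given by~\eqref{eq:der}.

Every $\mu$-derivative of the symbol satisfies~\eqref{eq:1dS1} with $\nu=1$, with constants decaying rapidly in~$\lambda$. On the dyadic piece at frequency $2^j$, the operator $\sk$ costs a factor $O(1)$. By~\eqref{eq:interp}, $|\sd|^{1/4}$ costs a factor $O(2^{j/4})$. Hence, for every $n$,
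\begin{equation}\label{eq:bdot}
\frac{\|b_\lambda\|_1}{\log(2+\lambda^{-1})}+\|\dot b_\lambda\|_1+\|\ddot b_\lambda\|_1+\|\sk\dot b_\lambda\|_2+\big\||\sd|^{1/4}\dot b_\lambda\big\|_2\lesssim\langle\lambda\rangle^{-n}.
\end{equation}

We also need the Riesz mean estimate
\begin{equation}\label{eq:riesz}
\mathcal E(L):=\sum_k\Big(1-\frac{\mu_k}L\Big)_+-\frac{|\Sigma|}{12\pi}L^2=O\big(\min(1,L^2)\big).
\end{equation}
It is a standard consequence of the wave parametrix~\cite{Hor,LS}. Indeed, let $\mathcal N$ be the counting function of the $\mu_k$, and let $\hat\psi\in C_0^\infty$ have small support and equal $1$ near the origin. In two dimensions one has $\mathcal N*\psi(L)=\frac{|\Sigma|}{4\pi}L^2+O(1)$, and there are $O(L)$ eigenvalues in $[L,L+1]$. The function $x_+-x_+*\psi$ decays rapidly. So removing $\psi$ changes $\int_0^L\mathcal N$ by $O(L)$, which gives~\eqref{eq:riesz}.

For $f\in C^2$ we insert $\mathsf s(x)=\int(\lambda-x)_+\mathsf s''(\lambda)\,d\lambda$ into~\eqref{eq:fibre}. This gives
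\begin{equation}\label{eq:model}
\tr f(B^0_\eps)=\mathfrak M(f)\,\frac{|\Sigma|}{\eps^2}+\int_0^\infty\lambda^2\mathsf s''(\lambda)\,\mathcal E(\lambda/\eps)\,\frac{d\lambda}\lambda .
\end{equation}

\begin{lem}\label{lem:sphere}
If $\Sigma$ is the round unit sphere and $f$ is an even polynomial with $f(0)=0$, then the integral in~\eqref{eq:model} equals $-\frac13I_0(f)\Le+o(\Le)$.
\end{lem}

\begin{proof}
As $\lambda\searrow0$, we have $b_\lambda\to\tau_3\ssb$ strongly. By~\eqref{eq:1dS1} with $\nu=\frac12$, also $\dot b_\lambda\to\tau_3\dot\gamma^\od$ in trace norm, where $U=1$. Lemma~\ref{lem:var} gives $\lambda\mathsf s'\to-2I_0(f)$. Since $(\lambda\p_\lambda)^3\mathsf s$ is bounded, it follows that $\lambda^2\mathsf s''\to2I_0(f)$.

The positive eigenvalues on the sphere are $k=1,2,\dots$, with multiplicity $2k$. Hence $\mathcal E(L)=\{L\}(1-\{L\})-\frac13+O(1/L)$, where $\{L\}$ is the fractional part. The mean value of this function is $-\frac16$.
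\end{proof}

\section{The logarithmic coefficient for polynomial test functions}\label{sec:poly}
In this section $f(z)=z^{2n}$. We call $(\bx_1,\dots,\bx_{2n})\in N^{2n}$ \emph{alternating} if, in cyclic order, consecutive points lie on opposite sides of~$\Sigma$. Then
\[
\tr B_\eps^{2n}=\int_{\rm alt}\Omega_\eps,\qquad \Omega_\eps=\tr\prod_{i=1}^{2n}\Gamma^{(\eps)}(\bx_i,\bx_{i+1}).
\]
We define $\Omega_0$ in the same way with the kernel of $\Gamma$.

\subsection{The coefficient as a residue}
Let $\varrho=\sum_id(\bx_i,\bx_{i+1})^2$, formed with any Riemannian distance on $N$. Let $\vartheta$ be a smooth function which vanishes near $0$ and equals $1$ on $[1,\infty)$.

\begin{lem}\label{lem:res}
There are numbers $\CR$, $C_j$ and $C_j'$ such that
\begin{align}
\tr B_\eps^{2n}&=C_0\eps^{-2}+C_1\eps^{-1}+\CR\Le+o\big(\Le\big),\label{eq:res1}\\
\int_{\rm alt}\vartheta(\varrho/\delta^2)\,\Omega_0&=C_0'\delta^{-2}+C_1'\delta^{-1}+\CR\log\tfrac1\delta+O(1)\qquad(\delta\searrow0).\label{eq:res2}
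\end{align}
The number $\CR$ is the integral over $\Sigma$ of a density which is local of weight two.
\end{lem}

\begin{proof}
By~\eqref{eq:scales}, $|\Gamma^{(\eps)}(\bx,\by)|\lesssim(d(\bx,\by)+\eps)^{-3}$ for $\bx\ne\by$. The kernel $d(\bx,\by)^{-3}$, restricted to points on opposite sides, defines a bounded operator on $L^2$. This follows from Hilbert's inequality, because its tangential integral is $O((|r|+|r'|)^{-1})$. So if one edge $(\bx_i,\bx_{i+1})$ is longer than a fixed small number, we may estimate its factor by a constant and obtain a contribution $O(1)$.

In the remaining configurations, all points are close to the foot point $u\in\Sigma$ of $\bx_1$. We use collar coordinates centered at $u$, and we collect $r_1,\bx_2,\dots,\bx_{2n}$ in a variable $w$. It ranges over a cone in $\R^{6n-2}$, and $|w|$ is comparable to the longest edge. Put $\Theta(w,\eps)=\prod_i(|\bx_i-\bx_{i+1}|+\eps)^{-3}$. Then
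\begin{equation}\label{eq:shell}
\int_{L\le|w|\le2L}\Theta(w,0)\,dw\lesssim L^{-2},\qquad\int_{|w|\le\eps}\Theta(w,\eps)\,dw\lesssim\eps^{-2}.
\end{equation}
For the first bound we may take $L=1$ by scaling. We average over tangential translations, drop the longest edge, and use the $L^2$-bound again.

Let $\check q_k$ be the inverse Fourier transform of $q_k$ in $\xi$. By~\eqref{eq:scales},
\[
\Gamma^{(\eps)}(\bx,\by)=\sum_{k=0}^2\int_\eps^\infty h^{k-4}\,\check q_k\Big(\bx,\frac{\bx-\by}h\Big)\,dh+O\big((|\bx-\by|+\eps)^{-1/2}\big)
\]
for $\eps\ge0$. We expand $\check q_k$ in its first argument, and also the volume densities, at the point~$u$. This gives
\[
\Omega_\eps=\sum_{k=0}^2P_k(u;w,\eps)+O\big((|w|+\eps)^{5/2}\,\Theta\big),\qquad|P_k|\lesssim(|w|+\eps)^k\,\Theta .
\]
Here $P_k$ is homogeneous of degree $k-6n$ in $(w,\eps)$, continuous in $\eps\ge0$, and local of weight~$k$.

By~\eqref{eq:shell}, the error term has a bounded integral. For $k=0,1$, extending the integration to the whole cone costs $O(1)$, and the result is a multiple of $\eps^{k-2}$. For $k=2$, dominated convergence on each dyadic shell gives~\eqref{eq:res1} with
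\begin{equation}\label{eq:dens}
\CR=\int_\Sigma du\int_{|w|=1}P_2(u;w,0).
\end{equation}

The same expansion at $\eps=0$ gives~\eqref{eq:res2} with the sharp cutoff $|w|>\delta$. The difference of the two cutoffs is supported where $|w|\asymp\delta$. After the substitution $w=\delta w'$, Taylor's formula in $\delta$ shows that it contributes only powers of $\delta$ and $O(1)$.
\end{proof}

The proof works in any collar coordinates, so any of them may be used in~\eqref{eq:dens}.

\subsection{Independence of the Cauchy surface}
\begin{lem}\label{lem:slice}
The number $\CR$ does not change when $N$ is deformed through spacelike Cauchy surfaces, with $\Sigma$ kept fixed.
\end{lem}

\begin{proof}
Describe the deformation by embeddings $\iota_\theta:N\to\mathscr M$ which are constant on $\Sigma$. We regard spinors as half-densities on $N$. The Dirac equation becomes $\p_\theta\psi=L_\theta\psi$, with a first-order operator $L_\theta=A^j\p_j+A^0$. The coefficients $A^j$ are linear in $\p_\theta\iota_\theta$, so they vanish on~$\Sigma$. The evolution is unitary, and therefore $\p_\theta\Gamma=[L_\theta,\Gamma]$.

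In $\p_\theta\Omega_0$, the two terms in which $L_\theta$ acts at $\bx_i$ combine to a divergence:
\[
\p_\theta\Omega_0=-\sum_i\frac\p{\p x_i^j}\,\Omega^j_i,\qquad\Omega^j_i=\tr\big(\cdots\Gamma(\bx_{i-1},\bx_i)\,A^j(\bx_i)\,\Gamma(\bx_i,\bx_{i+1})\cdots\big).
\]
Now $|A^j(\bx_i)|\lesssim|r_i|$, and $|r_i|$ is at most the length of each adjacent edge. So every divergence is $O(\Theta(w,0))$, and we may integrate by parts in $\bx_i$ without a boundary term. With $\varrho$ independent of $\theta$, we obtain
\[
\p_\theta\int_{\rm alt}\vartheta(\varrho/\delta^2)\,\Omega_0=\delta^{-2}\sum_i\int_{\rm alt}\vartheta'(\varrho/\delta^2)\,\frac{\p\varrho}{\p x_i^j}\,\Omega_i^j .
\]
The integrand is supported where $|w|\asymp\delta$. As at the end of the previous proof, the right side is a combination of $\delta^{-2}$ and $\delta^{-1}$ up to $O(1)$. By Proposition~\ref{prop:had}(2), this is uniform in $\theta$. Integrating in $\theta$ and comparing with~\eqref{eq:res2} proves the lemma.
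\end{proof}

\begin{lem}\label{lem:inv}
Let $K_\Sigma$ be the Gauss curvature of $\Sigma$. There are constants $\kappa_j$, depending only on $n$, such that
\begin{equation}\label{eq:inv}
\CR-\mathfrak L(f)=\int_\Sigma\Big(\kappa_1K_\Sigma+\kappa_2m^2+\kappa_3K_\perp+\kappa_4K_{\rm mix}+\kappa_5|\tr\II|^2+\kappa_6|\IIo|^2\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $(e_0,e_3)$ be the orthonormal normal frame of $\Sigma$ with $e_3=\p_r$. We boost it by a small angle $\varphi\in C^\infty(\Sigma)$. The geodesics tangent to the new $e_3$ sweep out a hypersurface which, near $\Sigma$, is a graph over $N$ of small slope. Multiplying the graph function by a cutoff in $r$ and by $\theta\in[0,1]$, we see that Lemma~\ref{lem:slice} applies. So we may compute $\CR$ on this hypersurface.

In Fermi coordinates, the two-jet of $g$ at $u\in\Sigma$ is a polynomial in the components of the curvature tensor, of $\II$ and $\nabla\II$, and of the connection form $\omega=g(\nabla e_3,e_0)$ and $\nabla\omega$. Hence the density in~\eqref{eq:dens} is a universal polynomial of weight two in these quantities and $m$. It is invariant under rotations of the tangent frame. It is also invariant under reflections, since conjugation by $\tau_1$ turns $\tau_3D+m\tau_1$ into $-\tau_3D+m\tau_1$.

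For constant $\varphi$, the components in a null normal frame are multiplied by powers of $e^\varphi$, and $\omega$ is unchanged. As $\CR$ does not depend on $\varphi$, only the boost invariant part of the density contributes. This part is a combination of
\[
m^2,\quad K_\parallel,\quad K_\perp,\quad K_{\rm mix},\quad|\tr\II|^2,\quad|\IIo|^2,\quad|\omega|^2,\quad\mathrm{div}\,\omega .
\]
The last term integrates to zero. For non-constant $\varphi$, the form $\omega$ changes by $\pm d\varphi$ and the first six terms do not change. So the coefficient of $|\omega|^2$ vanishes. Finally, the Gauss equation
\begin{equation}\label{eq:gauss}
K_\Sigma=K_\parallel+\tfrac14|\tr\II|^2-\tfrac12|\IIo|^2
\end{equation}
eliminates $K_\parallel$. By~\eqref{eq:weyl} and the Gauss--Bonnet theorem, $\mathfrak L(f)$ has the same form.
\end{proof}

\subsection{Computation of the constants}
\begin{prop}\label{prop:poly}
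We have $\CR=\mathfrak L(f)$.
\end{prop}

\begin{proof}
We test~\eqref{eq:inv} on examples. Both sides are local. So it suffices to prescribe the metric near one component of $\Sigma$, and to take a product metric near a second, parallel component.

\underline{Step 1: Reduction to one dimension.} Let $\Sigma$ be a flat torus and
\begin{equation}\label{eq:ex}
g=e^{2v}(-dt^2+dr^2)+e^{2\alpha}dy_1^2+e^{2\beta}dy_2^2,
\end{equation}
where $v,\alpha,\beta$ are functions of $r$ vanishing at $r=0$. Let $m=0$, and take a ground state. At tangential momentum $\xi'=(\xi_1,\xi_2)$, the generator of the translations in $t$ is $\tau_3\sd_\mu$, where
\[
\sd_\mu=\sigma_3p+\mathrm{Re}\,\mu(r)\,\sigma_1+\mathrm{Im}\,\mu(r)\,\sigma_2,\qquad\mu=\xi_1e^{v-\alpha}+i\xi_2e^{v-\beta}.
\]
Expand the symbol of $\Gamma$ in powers of $r$ and sort the terms by weight. This gives $\tau_3(\gamma_0+\gamma_1+\gamma_2+\cdots)$, where $\gamma_k$ is a polynomial in $r$ and has weight $k$ in the derivatives of $\mu$ at zero. The series in parentheses starts with the sign of the operator with constant mass $\mu(0)$. It is uniquely determined by the conditions that it has square one and commutes with $\sd_\mu$. Put
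\[
\mathsf t(\xi')=\sum_{k_1+\dots+k_{2n}=2}\tr\big(\gamma_{k_1}^\od\cdots\gamma_{k_{2n}}^\od\big).
\]
The integrals defining these traces converge absolutely. Indeed, all kernels decay exponentially, and the kernel of $\gamma^\od_k$ with $k\ge1$ is $O(|r-r'|^{-1/2})$.

Since $P_2$ is homogeneous of degree $-(6n-2)$, we may integrate over $|r_1|=1$ instead of $|w|=1$ in~\eqref{eq:dens}. A tangential Fourier transform turns this integral into the $\xi'$-integral of the diagonal of the above operator product at $r=\pm1$. By scaling, the radial $\xi'$-integral restores the integral over~$r$. The chirality gives a factor two, and so
\begin{equation}\label{eq:red}
\frac\CR{|\Sigma|}=\frac2{(2\pi)^2}\int_{|\xi'|=1}\mathsf t(\xi').
\end{equation}

\underline{Step 2: The one-dimensional coefficient.} For $|\xi'|=1$ write $\mu=e^{\ell+i\psi}$, so that $\ell(0)=0$. A constant phase can be removed by a constant unitary matrix. Hence, with all derivatives taken at $r=0$,
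\[
\mathsf t=A_1\ell''+A_2\ell'^2+A_3\psi'^2+A_4\psi''+A_5\ell'\psi' .
\]
The last two terms are odd in $\xi_2$ and drop out of~\eqref{eq:red}. Lemma~\ref{lem:var} gives $A_1=-\frac13c(f)$.

For $v=r$ and $\alpha=\beta=0$, the metric~\eqref{eq:ex} is the flat Rindler metric, and $\Sigma$ is totally geodesic. Then $\CR=0$ by Lemma~\ref{lem:inv}. Since $\ell=r$ and $\psi$ is constant, it follows that $A_2=0$.

For $\mu=e^{iqr}$ we have $\sd_\mu=e^{-iqr\sigma_3/2}(\sd+\frac q2)\,e^{iqr\sigma_3/2}$. By uniqueness, the series $\sum\gamma_k$ is the expansion of $e^{-iqr\sigma_3/2}\,\gamma\,e^{iqr\sigma_3/2}$ in $q$. These phases cancel pointwise in the cyclic product of kernels. Hence $A_3=0$.

\underline{Step 3: The constants $\kappa_3,\dots,\kappa_6$.} We have
\[
\ell''=v''-\xi_1^2\alpha''-\xi_2^2\beta''+2\xi_1^2\xi_2^2(\alpha'-\beta')^2 .
\]
The mean value over the unit circle is $v''-\frac12(\alpha''+\beta'')+\frac14(\alpha'-\beta')^2$. Now take $v'(0)=0$. Then
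\begin{gather*}
K_\parallel=-\alpha'\beta',\qquad K_\perp=-v'',\qquad K_{\rm mix}=-(\alpha''+\beta''+\alpha'^2+\beta'^2),\\
|\tr\II|^2=(\alpha'+\beta')^2,\qquad|\IIo|^2=\tfrac12(\alpha'-\beta')^2 .
\end{gather*}
By~\eqref{eq:weyl}, the mean value of $\ell''$ equals $-\frac32(2W-|\IIo|^2)$. So~\eqref{eq:red} gives $\CR=\frac{c(f)}{2\pi}(2W-|\IIo|^2)|\Sigma|=\mathfrak L(f)$. The last four invariants in~\eqref{eq:inv} are linearly independent on this family. Therefore $\kappa_3=\dots=\kappa_6=0$.

\underline{Step 4: The constant $\kappa_2$.} Let $v=\alpha=\beta=0$ and $m\ne0$. For $|\xi'|=1$, a constant unitary matrix turns the Hamiltonian into two copies of $\sigma_3p+\sqrt{1+m^2}\,\sigma_1$. The argument of Step~1 applies, with an expansion in $m$. Lemma~\ref{lem:var} with $U=m^2/2$ gives $\mathsf t=-\frac12I_0(f)m^2$. Hence $\CR=-\frac1{2\pi}I_0(f)m^2|\Sigma|$, and $\kappa_2=0$.

\underline{Step 5: The constant $\kappa_1$.} Let $m=0$, and let the spacetime near $\Sigma$ be $\R^{1,1}\times S^2$. Then $V_h=O(h^\infty)$ in trace norm. By~\eqref{eq:V1}, \eqref{eq:model} and Lemma~\ref{lem:sphere}, we have $\CR=-\frac13I_0(f)$. On the other hand $W=\frac13$, so that $\mathfrak L(f)=-4a(f)+\frac43c(f)=-\frac13I_0(f)$. Thus $\kappa_1=0$.
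\end{proof}

\section{Proof of the trace formula for non-smooth test functions}\label{sec:general}
\subsection{A uniform bound}
For $0\le t\le1$ and $\eps\le\frac12$ we define a measure on $\R$ by
\[
\nu_t(E)=\big\|\one_E(B^0_\eps+tV)\,V\big\|_2^2+\int_0^\infty\big\|\one_E(b_\lambda)\,\dot b_\lambda\big\|_2^2\,\min\Big(1,\frac\lambda\eps\Big)^2\,\frac{d\lambda}\lambda .
\]

\begin{lem}\label{lem:apriori}
Let $f\in C^2$ be even with $f(0)=0$. Suppose that
\[
|f'(z)-f'(z')|\le(w(z)+w(z'))\,|z-z'|
\]
for a measurable function $w\ge0$. Then
\[
|\Delta_\eps(f)|\lesssim\|f'\|_\infty\big(\Le+\eps_1^{-1}\big)+\sup_t\int w\,d\nu_t .
\]
\end{lem}

\begin{proof}
By~\eqref{eq:V1} we may replace $B_\eps$ by $B^0_\eps+V$. Apply Taylor's formula to $\tr f(B^0_\eps+tV)$. The linear term is bounded by~\eqref{eq:V2}. By~\eqref{eq:der}, the second derivative is at most $2\tr(Vw(B^0_\eps+tV)V)$ in absolute value. The term of order zero is given by~\eqref{eq:model}. There we use~\eqref{eq:riesz} and
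\[
|\lambda^2\mathsf s''(\lambda)|\le\|f'\|_\infty\|\ddot b_\lambda\|_1+2\tr\big(\dot b_\lambda\,w(b_\lambda)\,\dot b_\lambda\big),
\]
together with~\eqref{eq:bdot}.
\end{proof}

The following lemma compensates for the logarithmic singularity of $f''$.

\begin{lem}\label{lem:key}
We have $\nu_t(\R)\lesssim\Le$. Moreover, for every $\delta>0$ there are $\eps_1,\rho_0,\eps_0>0$ such that
\[
\nu_t([-\rho,\rho])\lesssim\frac{\log(1/\eps)}{\log^2(1/\rho)}+\delta\qquad\text{for all }\rho\le\rho_0,\ \eps\le\eps_0,\ t\in[0,1].
\]
The implicit constants do not depend on $\delta$ or $\eps_1$.
\end{lem}

\begin{proof}
\underline{Step 1: The integral over $\lambda$.} By~\eqref{eq:bdot}, its total mass is $O(\log\frac1\eps)$. Let $L$ be large, and let $E=[-\rho,\rho]$. The range $\lambda\ge L$ contributes $O(1/L)$. For $\lambda\le1/L$ we use~\eqref{eq:R1} and~\eqref{eq:small} with the parameter $\max(\rho,\lambda^{1/8})$. Together with~\eqref{eq:bdot}, this gives
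\[
\|\one_E(b_\lambda)\dot b_\lambda\|_2^2\lesssim\log^{-2}\rho+\log^{-2}\lambda .
\]
So this range contributes $O(\log\frac1\eps\,\log^{-2}\rho+1/\log L)$. By the second part of Lemma~\ref{lem:small}, the contribution of $[1/L,L]$ tends to zero with~$\rho$. It remains to treat the first term in $\nu_t$.

\underline{Step 2: Reduction to single functions.} We call a function $v$ on the cylinder an \emph{$h$-bump} if it vanishes on one side of $\Sigma$ and satisfies
\[
|v|+h|\nabla v|\le h^{-3/2}\langle d(\,\cdot\,,u)/h\rangle^{-4}
\]
on the other side, for some $u\in\Sigma$. For such a function,
\begin{equation}\label{eq:bump}
\|v\|+\|\sk v\|\lesssim1,\qquad\big\||D_0|^{1/4}v\big\|\lesssim h^{-1/4},\qquad\|M^{-1/2}v\|\lesssim h^{1/2}.
\end{equation}
The first bound holds because the factor $r$ in $\sk$ removes the jump. The second is~\eqref{eq:interp}. The third follows from the embedding $L^{4/3}(\Sigma)\subset H^{-1/2}(\Sigma)$.

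Let $e(h)$ be the supremum of $\|\one_E(B^0_\eps+tV)v\|$ over all $h$-bumps. Since $V_h$ has order one, each column $V_h(\,\cdot\,,\by)$ is an $h$-bump multiplied by $O(h^{-1/2}\langle r/h\rangle^{-2})$, where $r$ is the normal coordinate of~$\by$. Young's inequality on the multiplicative group gives
\begin{equation}\label{eq:young}
\big\|\one_E(B^0_\eps+tV)V\big\|_2^2\lesssim\int_0^\infty\bigg(\int_\eps^{\eps_1}e(h)\,\frac{(r/h)^{1/2}}{\langle r/h\rangle^2}\,\frac{dh}h\bigg)^2\frac{dr}r\lesssim\int_\eps^{\eps_1}e(h)^2\,\frac{dh}h .
\end{equation}
For $E=\R$ we have $e\lesssim1$, which completes the bound on the total mass.

\underline{Step 3: Intermediate scales.} Let $E=[-\rho,\rho]$ again. The operator $M$ commutes with $B^0_\eps$. So~\eqref{eq:V1} and~\eqref{eq:bump} give $\|VR_{\rho'}(B^0_\eps)v\|\lesssim h^{1/2}$ for every $h$-bump $v$. By~\eqref{eq:R1} and~\eqref{eq:R2},
\begin{equation}\label{eq:e}
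e(h)\lesssim\sup_v\|R_{\rho'}(B^0_\eps)v\|+h^{1/2}/\rho'\qquad\text{for }\rho\le\rho'\le1 .
\end{equation}
We apply~\eqref{eq:small} in each mode of~\eqref{eq:fibre} and use~\eqref{eq:bump}. This bounds the supremum by a constant times $1/\log(e/\rho')+(\eps/h)^{1/4}/\rho'$. Now choose $\rho'=\max(\rho,h^{1/4},(\eps/h)^{1/8})$. For $L\eps\le h\le\eps_1$ we obtain
\[
e(h)^2\lesssim\log^{-2}\rho+\log^{-2}h+\log^{-2}(h/\eps).
\]
The contribution of these $h$ to~\eqref{eq:young} is therefore at most a constant times
\[
\frac{\log(1/\eps)}{\log^2\rho}+\frac1{\log(1/\eps_1)}+\frac1{\log L}.
\]
We fix $\eps_1$ and $L$ so that the last two terms are less than $\delta$.

\underline{Step 4: The scale of the cutoff.} Let $\eps\le h\le L\eps$, and let $L'$ be large. By~\eqref{eq:bump}, the modes with $\eps\mu_k\notin[1/L',L']$ contribute $O((L/L')^{1/2}+L'^{-1/4})$ to the norm of an $h$-bump. The other modes satisfy $\sum_k\|v_k\|_*^2\lesssim L'^{1/2}$. Hence, by the second part of Lemma~\ref{lem:small}, the supremum in~\eqref{eq:e} tends to zero with $\rho'$, uniformly in $\eps$ and in these $h$.

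We first choose $\rho'=\rho_0$ small and then $\eps_0$ small. Then~\eqref{eq:e} gives $e(h)^2\log L\le\delta$, and the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}
\underline{Step 1: Functions of class $C^2$.} Lemmas~\ref{lem:apriori} and~\ref{lem:key} with $\eps_1=1$ give
\begin{equation}\label{eq:C2}
|\Delta_\eps(f)|\lesssim\|f\|_{C^2}\Le .
\end{equation}
For $f(z)=z^{2n}$, comparison with~\eqref{eq:res1} shows that $C_0=\mathfrak M(f)|\Sigma|$ and $C_1=0$. By Proposition~\ref{prop:poly}, the theorem holds for even polynomials vanishing at the origin. Since $|\mathfrak L(f)|\lesssim\|f'\|_\infty$, the bound~\eqref{eq:C2} extends it to all even $f\in C^2$ with $f(0)=0$.

\underline{Step 2: The singular part.} Let $\psi\in C_0^\infty(-1,1)$ be even and equal to $1$ on $[-\frac12,\frac12]$. Put $f^\rho(z)=f(z)\psi(z/\rho)$. Then
\[
\|(f^\rho)'\|_\infty\lesssim\rho\log\tfrac1\rho,\qquad|(f^\rho)''(z)|\lesssim\log\tfrac1{|z|}\quad\text{for }|z|\le\tfrac12,
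\]
uniformly for small $\rho$. Step~1 applies to $f-f^\rho$, and $\mathfrak L(f^\rho)\to0$ as $\rho\searrow0$. So it suffices to show that
\begin{equation}\label{eq:goal}
\lim_{\rho\searrow0}\ \limsup_{\eps\searrow0}\ \frac{|\Delta_\eps(f^\rho)|}{\log(1/\eps)}=0 .
\end{equation}

From $\|B_\eps\|_1\lesssim\eps^{-2}$ and~\eqref{eq:bdot} we get $|\Delta_\eps(f^{\eps^3})|\lesssim\eps\log\frac1\eps$. The function $G=f^\rho-f^{\eps^3}$ is of class $C^2$, and it is supported in the set $Z=\{\eps^3/2\le|z|\le\rho\}$. The divided difference of $G'$ vanishes unless one of its arguments, say $z$, lies in $Z$. In that case it is a mean of $G''$ over an interval with endpoint $z$, and so it is $O(\log\frac1{|z|})$. Hence Lemma~\ref{lem:apriori} applies with $w(z)=C\log\frac1{|z|}\,\one_Z(z)$.

Given $\delta$, choose $\eps_1,\rho_0,\eps_0$ as in Lemma~\ref{lem:key}. For $\rho\le\rho_0$ and small $\eps$,
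\[
\int w\,d\nu_t\lesssim\nu_t([-\rho,\rho])\log\frac1\rho+\int_{\eps^3/2}^\rho\nu_t([-z,z])\,\frac{dz}z\lesssim\Big(\frac1{\log(1/\rho)}+\delta\Big)\log\frac1\eps .
\]
So the upper limit in~\eqref{eq:goal} is $O(1/\log\frac1\rho+\delta)$. Letting $\rho\searrow0$ and then $\delta\searrow0$ proves~\eqref{eq:goal}. \qed

\section{Proof of the main theorems}\label{sec:proof}
\subsection{Proof of Theorem~\ref{thm:main}}
The function $\eta_\vk$ is analytic on $(0,1)$ and symmetric about~$\frac12$. So $f_\vk$ in~\eqref{eq:SB} is smooth on $[-1,1]\setminus\{0\}$, and we extend it smoothly beyond $\pm1$ as an even function. Near the origin it is of class $C^2$ if $\vk>1$, and it behaves like $-\frac14z^2\log|z|$ if $\vk=1$. Thus Condition~\ref{cond:f} holds, and Theorem~\ref{thm:trace} applies. The constant $\mathfrak M_\vk=\mathfrak M(f_\vk)$ is positive, because $0<\|b_\lambda\|\le1$ and $f_\vk>0$ on $[-1,1]\setminus\{0\}$.

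For $\vk>1$ we have
\[
2f_\vk(\sech\pi s)=\frac{\log(1+e^{-2\pi\vk|s|})-\vk\log(1+e^{-2\pi|s|})}{1-\vk}.
\]
Expanding the logarithms and integrating term by term gives
\[
I_0(f_\vk)=\frac{1+\vk}{12\vk},\qquad I_2(f_\vk)=\frac{7(1+\vk)(1+\vk^2)}{1440\,\vk^3}.
\]
By continuity, this also holds for $\vk=1$. Hence $a(f_\vk)=a_\vk$ and $c(f_\vk)=c_\vk$. \qed

\subsection{Proof of Corollary~\ref{cor:bh}}
A Killing horizon has no expansion and no shear. So $\II$ takes its values in a null line, and $|\IIo|^2=|\tr\II|^2=0$. By~\eqref{eq:gauss} and~\eqref{eq:weyl},
\[
W=K_\Sigma-\tfrac12\big(\mathrm{Ric}(e_1,e_1)+\mathrm{Ric}(e_2,e_2)\big)+\tfrac16\mathrm{Scal}.
\]
The first formula follows from the Gauss--Bonnet theorem and $2(c_1-a_1)=\frac7{180}$. On the Kerr--Newman horizon we have $\mathrm{Scal}=0$ and $\mathrm{Ric}(e_j,e_j)=Q^2(r_+^2+\mathsf a^2\cos^2\theta)^{-2}$. The area element is $(r_+^2+\mathsf a^2)\sin\theta\,d\theta\,d\varphi$. An elementary integration gives the second formula. \qed

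\subsection{Proof of Theorem~\ref{thm:diff}}
The two states have the same full symbol. So the corresponding operators $Q_h$ differ by $O(h^\infty)$ in trace norm. Put $B=\Gamma^\od$ and $\widetilde B=\widetilde\Gamma^\od$. By~\eqref{eq:scales} and Lemma~\ref{lem:Q}, the operators $Z_\eps=B_\eps-\widetilde B_\eps$ converge in trace norm to $Z=B-\widetilde B$, and $\widetilde B_\eps\to\widetilde B$ strongly. Therefore
\[
\tr f_\vk(B_\eps)-\tr f_\vk(\widetilde B_\eps)=\int_0^1\tr\big(f_\vk'(\widetilde B_\eps+tZ_\eps)Z_\eps\big)\,dt\longrightarrow\int_0^1\tr\big(f_\vk'(\widetilde B+tZ)Z\big)\,dt .
\]
By a theorem of Birman and Solomyak~\cite{BS}, $\|f(B)-f(\widetilde B)\|_1\lesssim\|f\|_{C^{1,1/2}}\|Z\|_1$. The function $f_\vk$ is a limit of even polynomials in this norm. For an even polynomial $f$, cyclicity of the trace shows that the last integral equals $\tr(f(B)-f(\widetilde B))$. It also shows that $\tr J(f(B)-f(\widetilde B))=0$, because $J$ anticommutes with $B$ and~$\widetilde B$. Both identities pass to $f_\vk$. Since $2\chi_\Lambda f_\vk(B)\chi_\Lambda=\eta_\vk(\chi_\Lambda\Pi\chi_\Lambda)$, this proves the limit formula.

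Finally, by finite propagation speed, the unitary evolution between two Cauchy surfaces through $\Sigma$ intertwines the projections $\chi_\Lambda$. So the limit does not depend on the Cauchy surface. \qed

\end{document}
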